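\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Int}{Int}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\SU}{\mathrm{SU}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Construction}[theorem]{Construction}

\begin{document}
\title[CP Violation in Lattice Yang--Mills Theory]{Spontaneous CP Violation in Lattice Yang--Mills Theory}
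\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study four-dimensional $\SU(N)$ lattice Yang--Mills theory with the Wilson action and a geometric $\theta$-term. For every bare coupling and all sufficiently large $N$, with the topological charge defined by Seiberg's prescription, we prove that the vacuum energy has exactly one singularity per period of $\theta$. It is a first-order transition at $\theta=\pi$, where two vacua coexist and CP is spontaneously broken. The basic mechanism is the fractional charge of intersecting center vortices, which suppresses walls between the branches of the vacuum energy. We also prove a form of the anomaly constraint of Gaiotto, Kapustin, Komargodski and Seiberg for all $N\ge2$ and all couplings. One consequence is that zeros of the partition function accumulate on every path from the origin to the line $\theta=\pi$ in the plane of couplings.
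\end{abstract}

\maketitle

\section{Introduction}

Yang--Mills theory in four dimensions has two parameters, a coupling constant and an angle $\theta$ that weights each bundle by its second Chern number. The angle is invisible in perturbation theory, so its effects have to be studied in a nonperturbative setting such as lattice gauge theory. On the lattice it makes the Boltzmann weight complex, which puts it beyond the reach of most probabilistic and numerical methods.

A basic prediction, going back to Witten~\cite{Wi1} and 't~Hooft~\cite{tH2}, is that a confining theory undergoes a phase transition as $\theta$ varies. For large $N$ the transition is expected to be of first order and to occur at $\theta=\pi$, with spontaneous violation of CP symmetry. To our knowledge, no transition in $\theta$ has been proved for four-dimensional $\SU(N)$ Yang--Mills theory, even on the lattice at infinite coupling.

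This paper proves the prediction for Seiberg's lattice $\theta$-term, at every bare coupling once $N$ is large enough. For every $N\ge 2$ and a larger class of $\theta$-terms, we prove that there is a transition in the sense of Yang and Lee~\cite{YL}.

We emphasize that these are theorems at fixed lattice spacing. In the first of them $N$ is large compared with the inverse coupling $\beta$, so the 't~Hooft coupling is strong. We do not treat the 't~Hooft scaling $\beta\sim N$ in that theorem, and we do not determine the order of the transition for small $N$.

\subsection*{Review of topological charge in smooth geometry}
For an $\SU(N)$-connection with curvature $F$ on the torus $T^4$, the \emph{topological charge}
\[
Q=\frac1{8\pi^2}\int\tr(F\wedge F)
\]
is an integer. The weight $e^{i\theta Q}$ is therefore $2\pi$-periodic in $\theta$. A reflection, which is the Euclidean form of CP, changes the sign of $Q$. Hence it is a symmetry at $\theta=0$ and at $\theta=\pi$.

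Following 't~Hooft~\cite{tH1}, one can also consider $\SU(N)/\Z_N$-bundles with a \emph{twist} $s\in\Z_N$ in the $12$-plane and a twist $t\in \Z_N$ in the $34$-plane. Such a bundle lifts to a $\mathrm U(N)$-bundle whose first Chern class has periods $s$ and $t$ on these planes, and then~\cite{vB}
\begin{equation}\label{eq:fractional}
Q=\int\Bigl(c_2-\frac{N-1}{2N}\,c_1^2\Bigr)\in\frac{st}N+\Z .
\end{equation}
This is the only topological input to our arguments.

\subsection*{Statement of results}
A \emph{topological density} is a gauge invariant function $q_c$ of the links of each hypercube $c$ whose sum $Q=\sum_cq_c$ obeys~\eqref{eq:fractional}; see Definition~\ref{def:density}. It is \emph{odd} if it changes sign under reflections, and \emph{reduced} if $|q_c|\le\frac12$. Seiberg's prescription~\cite{Se2} makes any density reduced by subtracting the nearest integer. Densities that are both odd and reduced exist for every $N$ (Proposition~\ref{prop:exist}).

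Put $\omega=e^{2\pi i/N}$. On the torus of side $L$, with twists $s,t$ represented by a plaquette cocycle $B$, the partition function is the Haar integral
\begin{equation}\label{eq:Z}
Z_L^{s,t}(\beta,\theta)=\int\exp\Bigl(\beta\sum_p\re\tr(\omega^{B_p}U_p)+i\theta\sum_cq_c(U,B)\Bigr)\,dU .
\end{equation}
We write $Z_L=Z_L^{0,0}$ for the ordinary periodic partition function. Our first result determines its behavior for all real $\theta$.

\begin{theorem}[First-order transition]\label{mainthm1}
For every $\epsilon>0$ there is an integer $b$, and for every $\beta\in\R$ there is then an $N_0$, with the following property. Let $N\ge N_0$ and let $q$ be any reduced topological density. There is a $C^1$ function $E\colon[0,\pi]\to\C$, holomorphic near $[0,\pi)$, such that as $L\to\infty$ through multiples of $2b$:
\begin{enumerate}[label=(\roman*)]
\item for $0\le\theta<\pi$ and all twists,
\[
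Z_L^{s,t}(\beta,\theta)=e^{-L^4E(\theta)}\bigl(1+O(e^{-L/b})\bigr);
\]
\item for $0\le\theta\le\pi$,
\[
\Bigl|E'(\theta)+\frac{d}{d\theta}\log\frac{\sin(\theta/2)}{\theta/2}\Bigr|\le\epsilon,
\]
and in particular $|E'(\pi)-1/\pi|\le\epsilon$;
\item if $q$ is odd, then $E$ is real and
\[
Z_L^{s,t}(\beta,\pi)=e^{-L^4E(\pi)}\bigl(1+\omega^{st}+O(e^{-L/b})\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Spontaneous CP violation]\label{cor:CP}
Take $\epsilon<1/\pi$ above. The vacuum energy $f(\theta)=-\lim L^{-4}\log|Z_L(\beta,\theta)|$ exists and is real analytic away from the odd multiples of $\pi$. It extends continuously to $\R$, and $f'(\pi-0)=-f'(\pi+0)>0$. If $q$ is odd, then
\[
\lim_{\theta\to\pi\mp0}\ \lim_{L\to\infty}\langle q_c\rangle_{L,\theta}=\pm iE'(\pi)\ne0 .
\]
\end{corollary}

\begin{remark}
The insensitivity to twists in (i) is 't~Hooft's criterion for confinement. In (iii), the case $s=t=0$ counts exactly two vacua, and the general case shows that they respond differently to a twist.
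\end{remark}

If the vacuum is unique and gapped, with no topological order, one expects $Z_L=e^{-L^4f}(1+o(1))$ as in (i). This behavior implies $Z_{2L}/Z_L^{16}\to1$. Our second result obstructs it without any small parameter. We call a point a \emph{limit of zeros} if each of its complex neighborhoods contains zeros of $Z_L$ for infinitely many even $L$.

\begin{theorem}[Anomaly constraint]\label{mainthm2}
Let $N\ge2$ and let $q$ be any odd topological density.
\begin{enumerate}[label=(\roman*)]
\item For each even $L\ge4$, every path in the real $(\beta,\theta)$-plane from the line $\theta=0$ to the line $\theta=\pi$ contains a point where $Z_{2L}\le\frac13Z_L^{16}$.
\item If $N$ is even, this inequality holds at $\theta=\pi$ for every $\beta$ and every even $L\ge4$.
\item If $q$ is bounded, every path from the origin to the line $\theta=\pi$ contains a limit of zeros. For each fixed $\beta$ near $0$, the functions $\theta\mapsto Z_L(\beta,\theta)$ have a limit of zeros in $(0,\pi]$.
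\end{enumerate}
\end{theorem}

\subsection{Related work}
Spontaneous CP violation in the strong interactions was first discussed by Dashen~\cite{Da}. The prediction for pure gauge theory rests on large $N$ scaling and holography~\cite{Wi1,Wi2}; see~\cite{VP} for a review and~\cite{KMYY} for numerical evidence when $N=2$. Azcoiti, Galante and Laliena~\cite{AGL} argue for a singularity in $\theta$ from assumptions on the distribution of $Q$.

The geometric lattice charge is due to L\"uscher~\cite{Lu}. Seiberg~\cite{Se1} solved the two-dimensional $\mathbb{CP}^{N-1}$ model at $\beta=0$ and found the function $\sin(\theta/2)/(\theta/2)$ that appears above; see also~\cite{PS}. Our expansion in branches follows that computation. He introduced the reduced charge in four dimensions in~\cite{Se2}, and a first-order transition at $\theta=\pi$ has long been the accepted strong coupling picture, e.g.,~\cite{Sch}. In two dimensions the local charges are themselves integration variables. In four dimensions they are strongly overlapping, discontinuous functions of the links, and the expansion of Osterwalder and Seiler~\cite{OS} applies only for small $\theta$.

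Gaiotto, Kapustin, Komargodski and Seiberg~\cite{GKKS} interpreted~\eqref{eq:fractional} as an anomaly, and argued by anomaly matching that the vacuum cannot stay trivial from $\theta=0$ to $\theta=\pi$. Abe and co-authors~\cite{AMOST} derived the anomaly on the lattice. Cox, Poppitz and Wandler~\cite{CPW} found the resulting degeneracy in the twisted Hilbert space. These last two results concern twisted boundary conditions, whereas Theorem~\ref{mainthm2} concerns the untwisted theory. To pass between the two we use 't~Hooft's exchange of axes~\cite{tH1}, and we read doubling ratios of partition functions as purities, as in recent work on the Haldane gap; see~\cite{Gr,Ta}.

That intersections of center vortices carry fractional charge is well known, e.g.,~\cite{ER}. In~\S\ref{sec:vortex} we turn this into a bilinear estimate, alongside the convolution bound for quasirandom groups~\cite{Go}. The contour formalism of~\S\ref{sec:contour} is that of Pirogov--Sinai theory with complex weights~\cite{BI,BBCK}. The symmetry used in~\S\ref{sec:stability} is the one behind the local Lee--Yang theorem of~\cite{BBCKK}.

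\section{Background}\label{sec:background}

\subsection{Discrete connections and twists}
Let $G=\SU(N)$, and let $X$ be the cubical complex $\Z^4$ or a quotient torus whose sides are even and at least $4$. Its closed cells of dimensions $1$, $2$, $3$ and $4$ are called links, plaquettes, cubes and hypercubes. A cell is specified by its directions and by its \emph{base point}, the vertex with the smallest coordinates. Distances are measured in the maximum norm.

A \emph{discrete connection} $U$ assigns a parallel transport $U_\ell\in G$ to each oriented link, with reversal acting by inversion. The holonomy around a plaquette is denoted $U_p$. We write $\E$ and $\|\cdot\|_r$ for the integral and the $L^r$ norm with respect to product Haar measure.

A cochain $z\in C^1(X;\Z_N)$ acts by $U\mapsto\omega^zU$. This preserves Haar measure and multiplies $U_p$ by $\omega^{dz(p)}$. On any box where $dz=0$ it is a gauge transformation. So if $q_c$ is a gauge invariant function of the links of a hypercube $c$ and $B$ is a $\Z_N$-valued $2$-cocycle, we may define
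\[
q_c(U,B):=q_c(\omega^zU),\qquad\text{where }dz=B\text{ on }c .
\]
On a torus, $B^{s,t}$ denotes the cocycle equal to $s$ on the $12$-plaquettes based at $x_1=x_2=0$, to $t$ on the $34$-plaquettes based at $x_3=x_4=0$, and to $0$ elsewhere. This is the cocycle in~\eqref{eq:Z}.

Two distinct parallel cells whose base points agree modulo $2$ are disjoint. Thus the hypercubes and plaquettes fall into $16+96=112$ classes of disjoint cells. If $\sigma$ runs over a finite set of these cells and $\phi_\sigma$ depends only on the links of $\sigma$, then H\"older's inequality and independence give
\begin{equation}\label{eq:holder}
\Bigl\|\prod_\sigma\phi_\sigma\Bigr\|_2\le\prod_\sigma\|\phi_\sigma\|_{224}.
\end{equation}

\subsection{Topological densities}

\begin{definition}\label{def:density}
A \emph{topological density} is a real, gauge invariant Borel function $q$ of the links of $[0,1]^4$ whose translates $q_c$ satisfy
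\begin{equation}\label{eq:quant}
\sum_cq_c(U,B^{s,t})\in\frac{st}N+\Z
\end{equation}
on every torus, for all $s,t$ and almost every $U$. It is \emph{odd} if it changes sign under each reflection $x_\mu\mapsto1-x_\mu$, and \emph{reduced} if $|q|\le\frac12$.
\end{definition}

\begin{remark}
Seiberg's density is the reduction of L\"uscher's, and the two agree on smooth fields; see~\cite[\S3]{KLNP}. The rule~\eqref{eq:quant} for L\"uscher's formulas is verified in~\cite{AMOST} for admissible fields, by an argument that applies wherever those formulas are defined. Since they single out an ordering of the axes, we include a variant that respects reflections.
\end{remark}

\begin{Construction}[Interpolating a discrete connection]\label{construction}
For a cell $\sigma$ of dimension at most $3$, let $\Gamma_\sigma$ be the compact group generated by the gauge transformations at its vertices and its coordinate reflections. For almost every $U$ we choose a smooth connection $A_\sigma(U)$ on $\sigma\times G$. It depends in a Borel and translation invariant way on the links of $\sigma$, and has two properties:
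\begin{enumerate}
\item its holonomy along each link $\ell$ is $U_\ell$, and it restricts to $A_{\sigma'}(U)$ on each face $\sigma'$;
\item each $\gamma\in\Gamma_\sigma$ extends from the vertices to a bundle map taking $A_\sigma(U)$ to $A_\sigma(\gamma U)$.
\end{enumerate}
The maps in (2) are unique, and hence compatible on faces, because an isomorphism of connections is determined by its value at one point.

On a link any connection with the right holonomy will do. On a plaquette take the connection with parallel curvature given by the shortest logarithm of $U_p$, which is almost surely unique. Since $\pi_1(G)=0$, it can be put in a gauge satisfying (1).

On a cube, almost surely the six numbers $\re\tr U_p$ are distinct and the holonomy is irreducible. The stabilizer of $U$ in $\Gamma_\sigma$ is then the constant center, which fixes every connection. Choose a Borel set of orbit representatives, and for these extend the boundary connection into the cube by a fixed linear extension operator. For any other point $\gamma U$ of the orbit, the bundle map in (2) is already given on the boundary. It extends over the cube since $\pi_2(G)=0$, and we use it to define $A_\sigma(\gamma U)$. The gauges and extensions can be chosen locally continuously in their data, and hence in a Borel way.
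\end{Construction}

\begin{proposition}\label{prop:exist}
For every $N\ge2$ there is an odd, reduced topological density.
\end{proposition}

\begin{proof}
Extend the connection of Construction~\ref{construction} from $\partial c$ into a hypercube $c$, and let $q_c\in[-\frac12,\frac12]$ be congruent to $\frac1{8\pi^2}\int_c\tr(F\wedge F)$ modulo $1$. This class is the Chern--Simons invariant of the boundary connection, so it is gauge invariant and odd by (2). If the class is $\frac12$, give $q_c$ the sign of $\prod_\mu(S_\mu^1-S_\mu^0)$, where $S_\mu^j$ is the sum of $\re\tr U_p$ over the face $x_\mu=j$. This sign is odd and almost surely nonzero. On the exceptional null set put $q_c=0$.

To verify~\eqref{eq:quant}, choose $z_c$ on each hypercube with $dz_c=B^{s,t}$, and write $z_c-z_{c'}=d\lambda_{cc'}$ on $c\cap c'$. By (2), the interpolations of $\omega^{z_c}U$ and $\omega^{z_{c'}}U$ are related by a transition function equal to $\omega^{\lambda_{cc'}}$ at the vertices. On a triple intersection the product of these functions is parallel. It therefore equals the constant $\omega^{\lambda_{cc'}+\lambda_{c'c''}+\lambda_{c''c}}$, a \v Cech representative of $\pm[B^{s,t}]$. We obtain an $\SU(N)/\Z_N$-bundle with twists $\pm(s,t)$ and a piecewise smooth connection, and~\eqref{eq:fractional} applies.
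\end{proof}

\subsection{Cluster expansions}\label{subsec:cluster}
The material in this subsection is standard; see~\cite{KP} and~\cite[Chapter~5]{FV}. Two sets of hypercubes \emph{touch} if their unions meet, and connectedness refers to this relation. A \emph{polymer} is a finite connected set $Y$ with one of at most $2^{81|Y|}$ decorations. Given complex activities $\kappa(Y)$ on a finite collection of polymers, let $\Xi$ be the sum of $\prod\kappa(Y)$ over families of pairwise non-touching polymers. A \emph{cluster} $\gamma$ is a set of polymers with connected union, and $|\gamma|$ is the sum of their sizes.

\begin{theorem}[Koteck\'y--Preiss]\label{thm:KP}
There is an absolute constant $\tau_0$ with the following property. If $\tau\ge\tau_0$ and $|\kappa(Y)|\le e^{-\tau|Y|/2}$ for all $Y$, then $\Xi=\exp\sum_\gamma\kappa^T(\gamma)$. Here $\kappa^T(\gamma)$ is a holomorphic function, with real Taylor coefficients, of the activities in $\gamma$ alone. For every hypercube $c$,
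\[
\sum_{\gamma\text{ touching }c}|\kappa^T(\gamma)|\,e^{4|\gamma|}\le e^{-\tau/4}.
\]
If the activities depend on a parameter and $|\kappa'(Y)|\le e^{-\tau|Y|/2}$, the same bound holds for the derivatives of $\kappa^T(\gamma)$.
\end{theorem}

In particular, suppose that on the torus of side $n$ the polymers with $|Y|\le n/2$ carry fixed translation invariant activities from $\Z^4$. Discarding the clusters with $|\gamma|>n/2$ gives
\begin{equation}\label{eq:torus}
\log\Xi=n^4\psi+O(e^{-n}),
\end{equation}
where $\psi$ is the sum of $\kappa^T(\gamma)$ over translation classes of clusters in $\Z^4$.

\section{Intersecting center vortices}\label{sec:vortex}

Fix a topological density $q$ and put $\chi_k(x)=e^{2\pi ikx}$. All identities below hold for almost every $U$. They hold also in the presence of a twist, which can be removed on any box by a change of variables, and so we omit the twist from the notation.

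\subsection{Local consequences of the quantization rule}

\begin{lemma}\label{lem:local}
\begin{enumerate}[label=(\roman*)]
\item For each link $\ell$, the sum $\sum_{c\supset\ell}q_c$ is independent of $U_\ell$ modulo $1$.
\item Let $y$ and $z$ be cochains on a hypercube $c$ such that $dy$ and $dz$ are the indicator functions of its $12$-plaquettes and its $34$-plaquettes, respectively. Then
\[
q_c(\omega^{sy+tz}U)\equiv q_c(\omega^{sy}U)+q_c(\omega^{tz}U)-q_c(U)+\frac{st}N\pmod1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The remaining terms of~\eqref{eq:quant} do not involve $U_\ell$, which proves (i). For (ii), add the identities~\eqref{eq:quant} for the twists $(s,t)$ and $(0,0)$, and subtract those for $(s,0)$ and $(0,t)$. A hypercube that is not based at the origin sees at most one of the two twists, so its four terms cancel. The hypercube at the origin gives the stated identity.
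\end{proof}

The cochain $dz$ is dual to a closed surface, called a center vortex. We next exhibit two small vortices that intersect in exactly two hypercubes, with opposite signs.

\begin{lemma}\label{lem:pair}
Let the hypercubes $c$ and $c'$ share a cube. There are cochains $y$ and $z$, supported within distance $2$ of $c$, such that for the connection $\omega^{sy+tz}U$:
\begin{enumerate}[label=(\roman*)]
\item each plaquette holonomy, and each $q_{c''}$ with $c''\ne c,c'$, depends on at most one of $s$ and $t$;
\item modulo integers and functions of $s$ alone or $t$ alone, $q_c\equiv-q_{c'}\equiv\pm st/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The permutations preserving the pair of planes $\{12,34\}$ act transitively on the axes. So it suffices to treat the case where $c$ is based at the origin and $c'$ at $(0,0,1,0)$. Let $z$ be the indicator function of the links in direction $4$ based at
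\[
x_1,x_2\in\{0,1\},\qquad x_3=1,\qquad x_4=0,
\]
and let $y$ be the indicator function of the links in direction $2$ based at
\[
x_1\in\{1,2\},\qquad x_2=0,\qquad x_3\in\{0,1,2\},\qquad x_4\in\{0,1\}.
\]
If $dz\ne0$ on the hypercube based at $x$, then $x_4=0$, $x_3\in\{0,1\}$ and $|x_1|\le1$. On such a hypercube $y$ vanishes when $x_2\ne0$ or $x_1=-1$. When $x_2=0$ and $x_1=1$ it equals $1$ on all the links in direction $2$, and so is closed. Hence $dy$ and $dz$ are both nonzero only on $c$ and $c'$. Since a plaquette lies in four hypercubes, (i) follows.

On both $c$ and $c'$, $dy$ is the indicator function of the $12$-plaquettes. The cochain $dz$ is the indicator function of the $34$-plaquettes on $c$, and its negative on $c'$. Lemma~\ref{lem:local}(ii) now gives (ii).
\end{proof}

\subsection{Bilinear estimates}
We use two kernels with small operator norm. For $j\ne0$, the kernel $\omega^{jst}$ on $L^2(\Z_N)$, with the uniform probability measure, has norm
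\begin{equation}\label{eq:fourier}
\bigl(\gcd(j,N)/N\bigr)^{1/2}\le(|j|/N)^{1/2}.
\end{equation}
Indeed, its product with its adjoint has as kernel the indicator function of $j(s-s')=0$. Averaging over $s$ and $t$ in Lemma~\ref{lem:local}(ii) gives at once
\begin{equation}\label{eq:equi}
|\E\chi_j(q_c)|\le(|j|/N)^{1/2}.
\end{equation}
Thus $q_c$ becomes equidistributed modulo $1$ as $N\to\infty$, uniformly in the choice of $q$.

Next let $g$ be a bounded class function on $G$ with mean zero. Convolution by $g$ acts on each isotypic component of $L^2(G)$ by a character coefficient of $g$ divided by the dimension. Nontrivial irreducible representations of $G$ have dimension at least $N$. So for every $h\in G$ the kernel $g(uu'h)$ on $L^2(G)$ has norm at most $\|g\|_2/N$.

\begin{definition}
Consider a finite product $\Psi=\prod_c\phi_c(q_c)\prod_{p\in P}g(U_p)$ with bounded functions $\phi_c$, absent factors being read as $\chi_0$. We say that $c$ has \emph{frequency} $k$ if $\phi_c=\chi_k$. A \emph{wall} is a pair of hypercubes that share a cube and have different frequencies. A plaquette $p\in P$ is \emph{free} if all the hypercubes meeting it have one and the same frequency.
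\end{definition}

\begin{proposition}\label{prop:bilinear}
Suppose that the frequencies in $\Psi$ differ by at most $J$.
\begin{enumerate}[label=(\roman*)]
\item Given $\nu$ walls at mutual distances at least $10$, we have $|\E\Psi|\le(J/N)^{\nu/2}\|\Psi\|_2$.
\item Given $\nu$ free plaquettes at mutual distances at least $10$, we have $|\E\Psi|\le(\|g\|_2/N)^\nu\|\Psi'\|_2$, where $\Psi'$ is $\Psi$ with the factors of these plaquettes removed.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), take cochains $y_i,z_i$ from Lemma~\ref{lem:pair} for the $i$th wall. For $s,t\in\Z_N^\nu$ put $U^{s,t}=\omega^{\sum(s_iy_i+t_iz_i)}U$. No hypercube is affected by two different walls, so for fixed $U$ the lemma gives a factorization
\[
\Psi(U^{s,t})=F_1(s)F_2(t)\prod_i\omega^{j_is_it_i},\qquad0<|j_i|\le J .
\]
Operator norms multiply under tensor products. By~\eqref{eq:fourier}, the average over $s$ and $t$ has modulus at most $(J/N)^{\nu/2}\|F_1\|_2\|F_2\|_2$, and $\|F_1\|_2\|F_2\|_2$ is the root mean square of $\Psi(U^{s,t})$. Now integrate over $U$, using the invariance of Haar measure and the Cauchy--Schwarz inequality.

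For (ii), let $u_i$ and $u_i'$ be the transports along two consecutive links of the $i$th plaquette, and fix all the other links. By Lemma~\ref{lem:local}(i), the product $\prod_c\phi_c(q_c)$ does not depend on $u$ or $u'$. No other plaquette contains two of the chosen links. Hence $\Psi=F_1(u)F_2(u')\prod_ig(u_iu_i'h_i)$ with $F_1F_2=\Psi'$, and we conclude in the same way.
\end{proof}

\section{A contour model for the branches}\label{sec:contour}

In this section and the next, $q$ is reduced. We choose three large integers in order: a block size $b\ge32$, a cutoff $K$, and then $N$. Put
\[
\eta=b^{-4},\qquad\tau=b^4/200,\qquad D_v=\{\theta\in\C:\operatorname{dist}(\theta,[0,\pi])\le\eta/v\}.
\]
We take $b$ so large that $\tau\ge\tau_0$ and $\eta\le\epsilon$.

\subsection{Expansion of the weight}
Let $I=\{1-K,\dots,K\}$. For $|x|\le\frac12$ we truncate the Fourier series of $e^{i\theta x}$:
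\[
e^{i\theta x}=\sum_{k\in I}a_k(\theta)\chi_k(x)+r_\theta(x),\qquad a_k(\theta)=\frac{\sin(\theta/2-\pi k)}{\theta/2-\pi k}.
\]
Since $|a_k/a_0|=|\theta|/|\theta-2\pi k|$, on $D_1$ we have
\begin{equation}\label{eq:ak}
|a_k|\le\frac{\alpha}{|2k-1|},\qquad\text{where }\alpha:=(1+\eta)|a_0|\ge\tfrac12 .
\end{equation}
The function $e^{i\theta x}$ is a multiple of the sawtooth $x$ plus a function with Fourier coefficients $O(k^{-2})$. The classical estimate for the sawtooth therefore gives $|r_\theta(x)|\le C/(1+K(\frac12-|x|))$ on $D_1$, where $C$ denotes an absolute constant. This majorant is continuous and periodic, so~\eqref{eq:equi} yields
\begin{equation}\label{eq:r}
\limsup_{N\to\infty}\ \sup_q\ \sup_{\theta\in D_1}\|r_\theta(q_c)\|_{224}\le CK^{-1/224}.
\end{equation}
The set $I$ is chosen so that the reflection $\theta^*=2\pi-\bar\theta$ in the line $\re\theta=\pi$ satisfies
\begin{equation}\label{eq:sym}
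a_{1-k}(\theta^*)=\overline{a_k(\theta)},\qquad r_{\theta^*}=\chi_1\overline{r_\theta}.
\end{equation}

We also write $e^{\beta\re\tr u}=w(1+g(u))$, where $g$ has mean zero and $w\ge1$ by Jensen's inequality. Schur--Weyl duality gives $\E|\tr u|^{2j}\le j!$. Hence $\|g\|_{224}\le M$ for some $M=M(\beta)$ that does not depend on $N$.

A \emph{labeling} $\lambda$ consists of a label $k_c\in I\cup\{*\}$ for each hypercube and a set $P$ of \emph{marked} plaquettes. With the conventions $a_*=1$ and $\chi_*=r_\theta$, expanding the integrand of~\eqref{eq:Z} gives
\begin{equation}\label{eq:expansion}
w^{-6L^4}Z_L^{s,t}=\sum_\lambda\Bigl(\prod_ca_{k_c}\Bigr)\E\Psi_\lambda,\qquad\Psi_\lambda=\prod_c\chi_{k_c}(q_c)\prod_{p\in P}g(U_p).
\end{equation}

\subsection{Contours}
Divide the torus into closed \emph{blocks} of side $b$. They form a torus $\T$ of large even side $n=L/b$, to which we apply the terminology of~\S\ref{subsec:cluster}.

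\begin{definition}
A block is \emph{pure of type} $k\in I$ if all its hypercubes have label $k$ and it contains no marked plaquette. It is \emph{good of type} $m\in\{0,1\}$ if all $81$ blocks touching it are pure of type $m$. Otherwise it is \emph{bad}. A \emph{pattern} is a division of $\T$ into bad blocks and good blocks of types $0$ and $1$, in which good blocks of different types do not touch. A \emph{contour} is a connected component $Y$ of the bad blocks of a pattern, together with the types of the good blocks touching it.
\end{definition}

The labelings with a given pattern are obtained by making the good blocks pure of their type and labeling each contour $Y$ independently. The conditions on $Y$ are that each of its blocks be bad, and that each of its blocks touching a good block of type $m$ be pure of type $m$. Let $\mathcal L(Y)$ denote the set of such labelings.

We recall the usual geometry of contours, e.g.,~\cite[\S3]{BBCK} or~\cite[Chapter~7]{FV}. A contour is \emph{small} if it lies in a box of side $n/2$. Its types are then constant on each component of its complement. We call $Y$ an \emph{$m$-contour} if the exterior component has type $m$. We write $\Int_jY$ for the union of the other components of type $j$, and put $V(Y)=Y\cup\Int_0Y\cup\Int_1Y$. For two small contours of a pattern, the sets $V(Y)$ are nested or do not touch. An innermost small $m$-contour can be \emph{erased} by making $V(Y)$ pure of type $m$. The contours that are not small form the \emph{network} $\Net$. Erasing all the small contours leaves a pattern $\T=\Net\cup\Lambda_0\cup\Lambda_1$, with $\Lambda_j$ of type $j$.

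For a small $m$-contour $Y$, extend each $\lambda\in\mathcal L(Y)$ by making every complementary component pure of its type, and define
\begin{equation}\label{eq:rho}
\Psi_{Y,\lambda}=\prod_c\chi_{k_c}(q_c)\chi_{-m}(q_c)\prod_{p\in P}g(U_p),\qquad
\rho(Y)=\sum_{\lambda\in\mathcal L(Y)}\Bigl(\prod_{c\subset Y}a_{k_c}\Bigr)\E\Psi_{Y,\lambda}.
\end{equation}
Only cells in $V(Y)$ contribute to $\Psi_{Y,\lambda}$. So $\rho(Y)$ is a translation invariant, entire function of $\theta$, independent of $L$ and of the twist. If $\bar Y$ denotes $Y$ with its types exchanged, then the substitution $k\mapsto1-k$ and~\eqref{eq:sym} give
\begin{equation}\label{eq:rhosym}
\rho(\bar Y;\theta^*)=\overline{\rho(Y;\theta)}.
\end{equation}
For a nonempty network we define $\rho(\Net)$ by~\eqref{eq:rho} without the factors $\chi_{-m}$. It may depend on the twist.

We say that a small contour \emph{lies in} $\Lambda\subset\T$ if $V(Y)$ does not touch $\T\setminus\Lambda$. Put $\vartheta_m=a_m^{b^4}$ and
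\[
\Xi_m(\Lambda)=\sum\vartheta_0^{v_0}\vartheta_1^{v_1}\prod_Y\rho(Y).
\]
The sum is over the patterns of exterior type $m$ all of whose contours are small and lie in $\Lambda$, and $v_j$ is the number of good blocks of type $j$ in $\Lambda$.

\begin{proposition}[Contour representation]\label{prop:contour}
We have
\[
w^{-6L^4}Z_L^{s,t}=\Xi_0(\T)+\omega^{st}\,\Xi_1(\T)+\sum_{\Net\ne\emptyset}\rho(\Net)\,\Xi_0(\Lambda_0)\,\Xi_1(\Lambda_1).
\]
\end{proposition}

\begin{proof}
If $\lambda'$ is obtained from $\lambda$ by erasing an innermost small contour $Y$, then $\Psi_\lambda=\Psi_{Y,\lambda}\Psi_{\lambda'}$. Thus $\Psi_\lambda=\Psi_{\Net,\lambda}\prod_Y\Psi_{Y,\lambda}$. When the network is empty and the exterior type is $m$, the first factor is $\chi_m(Q)=\omega^{mst}$.

Suppose that a link lies in a block outside $Y$. In the extended labeling of $Y$, all the hypercubes containing this link have the same label $0$ or $1$, and no marked plaquette contains it. By Lemma~\ref{lem:local}(i), $\Psi_{Y,\lambda}$ does not depend on this link. The same holds for $\Net$. The factors therefore depend on disjoint sets of links, and the integral in~\eqref{eq:expansion} factorizes. Summing over the labelings with a given pattern, and then over patterns, gives the result.
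\end{proof}

\subsection{The Peierls estimate}

\begin{proposition}\label{prop:peierls}
Given $b$ and $\beta$, there are $K$ and $N_0$ such that for $N\ge N_0$, every reduced density, and every small contour or nonempty network $Y$,
\[
|\rho(Y)|\le e^{-\tau|Y|}|\vartheta_0|^{|Y|}\qquad\text{on }D_1 .
\]
\end{proposition}

\begin{proof}
Define
\[
\delta=\max\Bigl\{2\sup_{D_1}\|r_\theta(q_c)\|_{224},\ (2K/N)^{1/2}\Bigr\},\qquad H=(1+M)^6\Bigl(1+\sum_{k\in I}\frac1{|2k-1|}\Bigr).
\]
Since $H=O(\log K)$, by~\eqref{eq:r} we can choose $K$ and then $N_0$ so that $H^{b^4}\delta^{1/48}\le2^{-b^4}$.

Fix a labeling of $Y$. Call a block \emph{excited} if it contains a hypercube labeled $*$, a hypercube of a wall, or a marked plaquette. Excited blocks belong to $Y$, and every other block is pure. Let $\nu_1$ be the number of excited blocks, and $\nu_2$ the number of unexcited blocks whose type is not $0$ or $1$. If a bad block touches no excited block, then all the blocks touching it are pure of one type, and this type is not $0$ or $1$. Hence
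\begin{equation}\label{eq:count}
|Y|\le81\nu_1+\nu_2 .
\end{equation}

A marked plaquette that is not free meets a starred hypercube or a wall. So each excited block meets a starred hypercube, a wall or a free plaquette. At least $\nu_1/16$ of the excited blocks have the same coordinates modulo $2$, and these are at mutual distances at least $b$. We thus find at least $\nu_1/48$ objects of a single one of the three kinds, at mutual distances at least $10$. Let $\nu_*$ be the total number of starred hypercubes. We claim that
\[
|\E\Psi_{Y,\lambda}|\le\delta^{\nu_1/48}\alpha^{\nu_*}M^{|P|}.
\]
For starred hypercubes this follows from~\eqref{eq:holder}, because $\|r_\theta(q_c)\|_{224}\le\alpha\delta$. For walls and free plaquettes it follows from Proposition~\ref{prop:bilinear} with $J=2K$, followed by~\eqref{eq:holder}.

Now use~\eqref{eq:ak}, take out a factor $\alpha$ for each hypercube of $Y$, and sum over labels and marks. In this sum we count each plaquette with the hypercube that has the same base point. An excited block contributes at most $H^{b^4}\delta^{1/48}\le2^{-b^4}$. An unexcited block contributes at most $2$ from the types $0$ and $1$, and at most $\sum_{k\ne0,1}|2k-1|^{-b^4}\le2^{-b^4}$ from the other types. There are at most $3^{|Y|}$ ways to sort the blocks into these three classes, and by~\eqref{eq:count} only those with $\nu_1+\nu_2\ge|Y|/81$ occur. Since $\alpha^{b^4}\le e|\vartheta_0|$, we obtain
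\[
|\rho(Y)|\le\bigl(6e\cdot2^{-b^4/81}|\vartheta_0|\bigr)^{|Y|}\le e^{-\tau|Y|}|\vartheta_0|^{|Y|}.\qedhere
\]
\end{proof}

\section{Stability from the maximum principle}\label{sec:stability}

Put $\hat\rho(Y)=\rho(Y)\vartheta_0^{-|Y|}$ and $\zeta=\vartheta_1/\vartheta_0=(\theta/(2\pi-\theta))^{b^4}$. Summing first over the outermost contours and then iterating inside them gives the usual polymer representation
\begin{equation}\label{eq:polymer}
\Xi_0(\Lambda)=\vartheta_0^{|\Lambda|}\sum\prod_Y\kappa(Y),\qquad\kappa(Y)=\hat\rho(Y)\frac{\Xi_1(\Int_1Y)}{\Xi_0(\Int_1Y)}.
\end{equation}
The sum is over families of pairwise non-touching $0$-contours lying in $\Lambda$. This identity is purely algebraic, and holds for any weights for which the denominators are nonzero. To apply Theorem~\ref{thm:KP} we must bound the ratio in $\kappa(Y)$. We do this by embedding the weights at one value of $\theta$ in a family with an exact Lee--Yang symmetry.

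\begin{proposition}\label{prop:stable}
Let $\theta\in D_2$ with $\re\theta\le\pi$. For every $\Lambda\subset\T$ we have $\Xi_0(\Lambda)\ne0$ and $|\Xi_1(\Lambda)|\le|\Xi_0(\Lambda)|$. Moreover $|\Xi_1(\T)|\le|\zeta|^{n^3}|\Xi_0(\T)|$.
\end{proposition}

\begin{proof}
Suppose first that $x:=b^4(\pi-\re\theta)>0$. From $|2\pi-\theta|^2-|\theta|^2=4\pi(\pi-\re\theta)$ we get $|\zeta|^2\le e^{-x/4}$. For a small contour with $|Y|=v$ define
\[
A_Y=\frac{\hat\rho(Y)-\zeta^v\,\overline{\hat\rho(\bar Y)}}{1-|\zeta|^{2v}}.
\]
The denominator is at least $\min(x,1)/5$. The numerator has modulus at most $2e^{-\tau v}$, and it vanishes on the line $\re\theta=\pi$ by~\eqref{eq:sym} and~\eqref{eq:rhosym}. Cauchy's estimate gives $|\hat\rho'|\le2b^4e^{-\tau v}$ and $|\zeta'|\le2eb^4$ on $D_2$. Integrating along the horizontal segment from that line shows that the numerator is also at most $10vxe^{-\tau v}$. Therefore $|A_Y|\le50ve^{-\tau v}$.

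Keeping $\theta$ fixed, introduce a variable $\xi$ with $|\xi|\le1$ and the weights
\[
\rho_\xi(Y)=A_Y+\xi^{|Y|}\,\overline{A_{\bar Y}},\qquad|\rho_\xi(Y)|\le e^{-\tau|Y|/2}.
\]
Let $\Pi_m(\Lambda;\xi)$ be the polynomial obtained from $\Xi_m(\Lambda)$ by replacing $\vartheta_0,\vartheta_1,\rho$ by $1,\xi,\rho_\xi$. Substitution gives $\rho_\zeta=\hat\rho$, so that $\Xi_m(\Lambda)=\vartheta_0^{|\Lambda|}\Pi_m(\Lambda;\zeta)$. On the unit circle $\rho_\xi(\bar Y)=\xi^{|Y|}\overline{\rho_\xi(Y)}$, and exchanging the two types gives
\begin{equation}\label{eq:circle}
\Pi_1(\Lambda;\xi)=\xi^{|\Lambda|}\,\overline{\Pi_0(\Lambda;\xi)},\qquad|\xi|=1 .
\end{equation}

We show by induction on $|\Lambda|$ that $\Pi_0(\Lambda)\ne0$ and $|\Pi_1(\Lambda)|\le|\Pi_0(\Lambda)|$ on the closed unit disc. By the inductive hypothesis, the activities in the representation~\eqref{eq:polymer} of $\Pi_0(\Lambda)$ are bounded by $e^{-\tau|Y|/2}$. Theorem~\ref{thm:KP} shows that $\Pi_0(\Lambda)\ne0$. The ratio $\Pi_1(\Lambda)/\Pi_0(\Lambda)$ is then holomorphic, and has modulus $1$ on the circle by~\eqref{eq:circle}. The maximum principle completes the induction.

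In a pattern without network, the maximal sets $V(Y)$ do not touch, and none of them contains a full circle of blocks in direction $1$. So each of these $n^3$ circles contains an exterior block. Hence $\xi^{n^3}$ divides $\Pi_1(\T;\xi)$, and the Schwarz lemma gives the last assertion.

The inequalities extend to $\re\theta=\pi$ by continuity. Nonvanishing there follows from~\eqref{eq:polymer} by the same induction.
\end{proof}

The jump of the derivative requires estimates that remain valid at the endpoint $\theta=\pi$.

\begin{lemma}\label{lem:derivative}
For every small $0$-contour, $\kappa(Y)$ is holomorphic near $[0,\pi]$ and $|\kappa'(Y)|\le e^{-\tau|Y|/2}$ on $[0,\pi]$.
\end{lemma}

\begin{proof}
We show by induction on $|\Lambda|$ that $\Xi_0(\Lambda)\ne0$ and $|\Xi_1(\Lambda)|\le e|\Xi_0(\Lambda)|$ on $D_{|\Lambda|+2}$. Let $Y$ lie in $\Lambda$ and put $v=|\Int_1Y|$, so that $v<|\Lambda|$ and $v\le|Y|^4$. By the inductive hypothesis, $\kappa(Y)$ is holomorphic and bounded by $e^{1-\tau|Y|}$ on $D_{v+2}$. Since $b^4=200\tau$, Cauchy's estimate gives
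\begin{equation}\label{eq:kappaprime}
|\kappa'(Y)|\le b^4(v+3)^2e^{1-\tau|Y|}\le e^{-\tau|Y|/2}\qquad\text{on }D_{v+3}\supset D_{|\Lambda|+2}.
\end{equation}
By Theorem~\ref{thm:KP}, $\Xi_0(\Lambda)$ has no zeros on $D_{|\Lambda|+2}$, and its logarithmic derivative there is bounded by $|\Lambda|(b^4|a_0'/a_0|+1)$. Since $|a_0'/a_0|=1/\pi$ at $\theta=\pi$, this bound is at most $b^4|\Lambda|/2$ when $|\theta-\pi|\le\eta$.

For $\re\theta\le\pi$ the required inequality is Proposition~\ref{prop:stable}. Otherwise $\theta$ and $\theta^*$ both lie in the disc of radius $\eta/(|\Lambda|+2)$ about $\pi$, and~\eqref{eq:sym} and~\eqref{eq:rhosym} give
\[
|\Xi_1(\Lambda;\theta)|=|\Xi_0(\Lambda;\theta^*)|\le e^{b^4|\Lambda||\theta-\theta^*|/2}\,|\Xi_0(\Lambda;\theta)|\le e\,|\Xi_0(\Lambda;\theta)|.
\]
This completes the induction, and~\eqref{eq:kappaprime} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm1}]
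Let $\theta\in D_2$ with $\re\theta\le\pi$. By Propositions~\ref{prop:peierls} and~\ref{prop:stable} we have $|\kappa(Y)|\le e^{-\tau|Y|}$. These activities do not depend on $n$, so~\eqref{eq:torus} gives
\[
\Xi_0(\T)=(\vartheta_0e^\psi)^{n^4}\bigl(1+O(e^{-n})\bigr).
\]
The function $\psi$ is holomorphic in the interior of the region considered, which contains $[0,\pi)$. By Lemma~\ref{lem:derivative} it is $C^1$ on $[0,\pi]$, with $|\psi'|\le1$. Define
\[
E=-6\log w-\log a_0-\eta\psi .
\]
Then (ii) holds because $\eta\le\epsilon$.

We next bound the networks in Proposition~\ref{prop:contour}. The sets $\Lambda_0$ and $\Lambda_1$ do not touch, so Proposition~\ref{prop:stable} gives $|\Xi_0(\Lambda_0)\Xi_1(\Lambda_1)|\le|\Xi_0(\T\setminus\Net)|$. A small contour cannot surround a component of $\Net$. Hence the cluster expansions for $\T$ and $\T\setminus\Net$ differ only in clusters touching $\Net$. Together with Proposition~\ref{prop:peierls} this yields
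\[
|\rho(\Net)\,\Xi_0(\Lambda_0)\,\Xi_1(\Lambda_1)|\le e^{(1-\tau)|\Net|}\,|\Xi_0(\T)|.
\]
Each contour of a network has more than $n/2$ blocks, and at most $e^{100v}$ contours of size $v$ contain a given block. So
\[
\sum_{\Net\ne\emptyset}e^{(1-\tau)|\Net|}\le\exp\Bigl(n^4\sum_{v>n/2}e^{(101-\tau)v}\Bigr)-1=O(e^{-n}).
\]
We conclude that, uniformly in $\theta$,
\begin{equation}\label{eq:final}
Z_L^{s,t}=e^{-L^4E(\theta)}\Bigl(1+\omega^{st}\,\frac{\Xi_1(\T)}{\Xi_0(\T)}+O(e^{-n})\Bigr).
\end{equation}
For $\re\theta<\pi$ the ratio is bounded by $|\zeta|^{n^3}$ with $|\zeta|<1$. This proves (i), locally uniformly in a complex neighborhood of $[0,\pi)$.

Finally let $q$ be odd and $\theta$ real. The coefficients $a_k$ are real and $r_\theta(-x)=\overline{r_\theta(x)}$. So a reflection of the lattice of blocks takes each weight $\rho(Y)$ to its complex conjugate. It follows that $\psi$ and $\Xi_0(\T)$ are real. At $\theta=\pi$ we have $\Xi_1(\T)=\overline{\Xi_0(\T)}$ by~\eqref{eq:sym} and~\eqref{eq:rhosym}. The ratio in~\eqref{eq:final} is then $1$, which proves (iii).
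\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CP}]
For real $\theta$, the function $|Z_L|$ is even and $2\pi$-periodic. By~\eqref{eq:final}, $f=\re E$ on $(-\eta/2,\pi)$. Together with (ii) this gives the statements about $f$. The convergence is locally uniform in the complex domain, so we may differentiate:
\[
\langle q_c\rangle_{L,\theta}=-iL^{-4}\partial_\theta\log Z_L\longrightarrow iE'(\theta),\qquad0\le\theta<\pi .
\]
If $q$ is odd, this expectation changes sign under $\theta\mapsto2\pi-\theta$, and the result follows.
\end{proof}

\section{The anomaly constraint at every coupling}\label{sec:anomaly}

Now let $N\ge2$ be arbitrary, let $q$ be odd but not necessarily reduced, and let $\beta$ and $\theta$ be real. Each plaquette lies in four hypercubes, so the integrand of~\eqref{eq:Z} is the product of the bounded functions
\[
\Phi_c=\exp\Bigl(\frac\beta4\sum_{p\subset c}\re\tr U_p+i\theta q_c\Bigr).
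\]

\subsection{Transfer operators and electric flux}
Fix a direction $\mu$. Multiply the $\Phi_c$ in the slab $0\le x_\mu\le1$ and integrate over the links in direction $\mu$. This gives a bounded kernel $T_\mu(U,U')$ on the connections of a three-dimensional slice. Reflecting the slab conjugates the kernel, since $q$ is odd. Thus $T_\mu$ is self-adjoint and Hilbert--Schmidt. For an even side $L_\mu$, the operator $T_\mu^{L_\mu}$ is positive and its trace is the untwisted partition function.

The same construction in direction $3$, in the presence of the twist $s=1$, gives a self-adjoint operator $\widetilde T_3$. On the slab $0\le x_3\le1$, the twist $t$ is the coboundary of the cochain equal to $t$ on the links in direction $4$ based at $x_3=1$, $x_4=0$. Multiplying these links by $\omega^{\pm1}$ defines a unitary operator $C_3$ with $C_3^N=1$. It commutes with $\widetilde T_3$, because acting on both slices at once is the action of a closed cochain. In the same way there is a unitary $C_1$ commuting with $T_1$. With suitable choices of the signs,
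\begin{equation}\label{eq:traces}
Z^{1,t}=\Tr\bigl(C_3^t\,\widetilde T_3^{L_3}\bigr),\qquad Z^{1,0}=\Tr\bigl(C_1T_1^{L_1}\bigr).
\end{equation}
In particular $0\le Z^{1,0}\le Z^{0,0}$ on every torus.

\begin{definition}
For $k\in\Z_N$, the \emph{weight of the electric flux} $k$ is
\[
W_k(\beta,\theta)=\frac1N\sum_{t\in\Z_N}\omega^{-kt}Z_L^{1,t}(\beta,\theta).
\]
The flux $k$ is \emph{dominant} if $W_k>\frac12\sum_jW_j$.
\end{definition}

By~\eqref{eq:traces}, $W_k$ is the trace of $\widetilde T_3^L$ on an eigenspace of $C_3$. So $W_k\ge0$, and at most one flux is dominant. Complex conjugation and~\eqref{eq:quant} give
\begin{equation}\label{eq:witten}
W_{-k}(\beta,-\theta)=W_k(\beta,\theta)=W_{k+1}(\beta,\theta+2\pi).
\end{equation}
The next lemma detects a dominant flux from untwisted partition functions alone.

\begin{lemma}\label{lem:dominant}
If $Z_{2L}>\frac13Z_L^{16}$, then there is a dominant flux.
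\end{lemma}

\begin{proof}
For a nonzero positive trace class operator $S$, the purity $\Tr S^2/(\Tr S)^2$ is at most the share of the largest eigenvalue in $\Tr S$. In particular it is at most $1$.

Double the sides of the torus one at a time, in the order $3,1,2,4$. Let $Z_{(0)}=Z_L,\dots,Z_{(4)}=Z_{2L}$ be the untwisted partition functions along the way. Since $0\le Z_{(i)}\le Z_{(i-1)}^2$ and $Z_{(4)}>0$, they are all positive. The purities $p_i=Z_{(i)}/Z_{(i-1)}^2$ satisfy
\[
(p_1p_2)^4\ge p_1^8p_2^4p_3^2p_4=Z_{2L}/Z_L^{16}>\tfrac13>\bigl(\tfrac34\bigr)^4 .
\]
Let $\widetilde Z_{(i)}$ be the corresponding partition functions with twist $(1,0)$. On the once doubled torus, the largest eigenvalue of $T_1^L$ has share at least $p_2$. Diagonalizing $C_1$ and $T_1$ together in~\eqref{eq:traces} gives $\widetilde Z_{(1)}=|\widetilde Z_{(1)}|\ge(2p_2-1)Z_{(1)}>0$. Hence $0<\widetilde Z_{(0)}\le Z_{(0)}$ and
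\[
\widetilde Z_{(1)}/\widetilde Z_{(0)}^2\ge(2p_2-1)p_1\ge2p_1p_2-1>\tfrac12 .
\]
The left side is the purity of $\widetilde T_3^L$ on the original torus. So one joint eigenvector of $\widetilde T_3$ and $C_3$ carries more than half of the trace, and its flux is dominant.
\end{proof}

\subsection{Zeros of the partition function}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
By~\eqref{eq:witten}, a dominant flux satisfies $k=-k$ when $\theta=0$, and $k=1-k$ when $\theta=\pi$. The second equation has no solution for even $N$, so Lemma~\ref{lem:dominant} proves (ii). If (i) failed, there would be a dominant flux at every point of the path. It would be constant, since the $W_k$ are continuous. It would then satisfy both equations, which is impossible for $N\ge2$.

For (iii), suppose that the path contains no limit of zeros. By compactness there is $r>0$ such that, for all large even $L$, the entire function $Z_L$ has no zeros in $\C^2$ within Euclidean distance $4r$ of the path. Choose points $x_0=(0,0),x_1,\dots,x_j$ on the path, with consecutive distances less than $r$, such that the complex balls $B(x_i,r)$ cover it. On each $B(x_i,4r)$ let $h_L$ be the logarithm of $Z_L$ that is real at real points. These branches agree on overlaps.

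Since $q$ is bounded, $\re h_L\le C L^4$ for a constant $C$ independent of $L$, and $h_L(x_0)=0$. We apply the Borel--Carath\'eodory inequality on complex lines through $x_0,x_1,\dots$ in turn. This gives $h_L=O(L^4)$ on every $B(x_i,3r)$.

We may take $r$ so small that $|\Phi_c-1|\le e^{-\tau_0/2}$ on $B(x_0,r)$. There $Z_L$ is a polymer partition function with activities $\E\prod_{c\in Y}(\Phi_c-1)$. By~\eqref{eq:torus}, the function $\Delta_L=16h_L-h_{2L}$ is exponentially small in $L$ on $B(x_0,r)$. If $\Delta_L$ is exponentially small on $B(x_i,r)$, then by the three circles theorem it is exponentially small on $B(x_i,2r)\supset B(x_{i+1},r)$. Hence $Z_{2L}/Z_L^{16}\to1$ uniformly along the path, contradicting (i).

For fixed small $\beta$ the same argument applies in the single variable $\theta$ along $[0,\pi]$, starting from $h_L=O(L^4)$ at $\theta=0$. The polymer expansion excludes zeros near $\theta=0$, and the result follows.
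\end{proof}

\section{Conclusion and outlook}

We have shown that the fractional charge of twisted bundles controls the $\theta$-dependence of lattice Yang--Mills theory in two ways. Used locally, it makes walls between branches costly when $N$ is large. For reduced charges this gives the first-order transition and the two CP-violating vacua at $\theta=\pi$, whichever interpolation defines the charge. Used globally, it forces a transition in the sense of Yang and Lee for every $N$.

Several questions remain. Our estimate for walls averages over the whole center of $\SU(N)$, and the Wilson action suppresses most of these fluctuations when $\beta$ is of order $N$. Reaching the 't~Hooft regime, and ultimately the continuum, will require another source of wall tension. For $N=2$ and $N=3$, Theorem~\ref{mainthm2} holds at arbitrarily weak coupling, but it does not decide between CP violation, deconfinement and a massless point.

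\begin{thebibliography}{99}
\bibitem{AMOST} M. Abe, O. Morikawa, S. Onoda, H. Suzuki and Y. Tanizaki, \emph{Topology of $SU(N)$ lattice gauge theories coupled with $\Z_N$ 2-form gauge fields}, arXiv:2303.10977.
\bibitem{AGL} V. Azcoiti, A. Galante and V. Laliena, \emph{Theta-vacuum: phase transitions and/or symmetry breaking at $\theta=\pi$}, Prog. Theor. Phys. 109 (2003), 843.
\bibitem{vB} P. van Baal, \emph{Some results for $SU(N)$ gauge-fields on the hypertorus}, Comm. Math. Phys. 85 (1982), 529.
\bibitem{BBCKK} M. Biskup, C. Borgs, J. T. Chayes, L. J. Kleinwaks and R. Koteck\'y, \emph{Partition function zeros at first-order phase transitions: a general analysis}, Comm. Math. Phys. 251 (2004), 79.
\bibitem{BBCK} M. Biskup, C. Borgs, J. T. Chayes and R. Koteck\'y, \emph{Partition function zeros at first-order phase transitions: Pirogov--Sinai theory}, J. Stat. Phys. 116 (2004), 97.
\bibitem{BI} C. Borgs and J. Z. Imbrie, \emph{A unified approach to phase diagrams in field theory and statistical mechanics}, Comm. Math. Phys. 123 (1989), 305.
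\bibitem{CPW} A. A. Cox, E. Poppitz and F. D. Wandler, \emph{The mixed 0-form/1-form anomaly in Hilbert space: pouring the new wine into old bottles}, JHEP 10 (2021), 069.
\bibitem{Da} R. Dashen, \emph{Some features of chiral symmetry breaking}, Phys. Rev. D 3 (1971), 1879.
\bibitem{ER} M. Engelhardt and H. Reinhardt, \emph{Center projection vortices in continuum Yang--Mills theory}, Nucl. Phys. B 567 (2000), 249.
\bibitem{FV} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.
\bibitem{GKKS} D. Gaiotto, A. Kapustin, Z. Komargodski and N. Seiberg, \emph{Theta, time reversal and temperature}, JHEP 05 (2017), 091.
\bibitem{Go} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008), 363.
\bibitem{Gr} T. Grover, \emph{Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states}, arXiv:2611.07400.
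\bibitem{tH1} G. 't Hooft, \emph{A property of electric and magnetic flux in non-abelian gauge theories}, Nucl. Phys. B 153 (1979), 141.
\bibitem{tH2} G. 't Hooft, \emph{Topology of the gauge condition and new confinement phases in non-abelian gauge theories}, Nucl. Phys. B 190 (1981), 455.
\bibitem{KLNP} F. Karsch, M. L. Laursen, T. Neuhaus and B. Plache, \emph{Vacuum tunneling and periodic structure in lattice Higgs models}, arXiv:hep-lat/9302005.
\bibitem{KMYY} R. Kitano, R. Matsudo, N. Yamada and M. Yamazaki, \emph{Peeking into the $\theta$ vacuum}, arXiv:2102.08784.
\bibitem{KP} R. Koteck\'y and D. Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. 103 (1986), 491.
\bibitem{Lu} M. L\"uscher, \emph{Topology of lattice gauge fields}, Comm. Math. Phys. 85 (1982), 39.
\bibitem{OS} K. Osterwalder and E. Seiler, \emph{Gauge field theories on a lattice}, Ann. Physics 110 (1978), 440.
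\bibitem{PS} J. C. Plefka and S. Samuel, \emph{A strong-coupling analysis of the lattice $CP^{N-1}$ models in the presence of a $\theta$ term}, arXiv:hep-lat/9612004.
\bibitem{Sch} G. Schierholz, \emph{Theta vacua, confinement and the continuum limit}, arXiv:hep-lat/9412083.
\bibitem{Se1} N. Seiberg, \emph{Topology in strong coupling}, Phys. Rev. Lett. 53 (1984), 637.
\bibitem{Se2} N. Seiberg, \emph{Analytic study of $\theta$ vacua on the lattice}, Phys. Lett. B 148 (1984), 456.
\bibitem{Ta} H. Tasaki, \emph{On the uniqueness of translation-invariant ground states of the $S=1$ Heisenberg and $J$--$D$ antiferromagnetic chains}, arXiv:2610.34330.
\bibitem{VP} E. Vicari and H. Panagopoulos, \emph{$\theta$ dependence of $SU(N)$ gauge theories in the presence of a topological term}, Phys. Rep. 470 (2009), 93.
\bibitem{Wi1} E. Witten, \emph{Large $N$ chiral dynamics}, Ann. Physics 128 (1980), 363.
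\bibitem{Wi2} E. Witten, \emph{Theta dependence in the large $N$ limit of four-dimensional gauge theories}, Phys. Rev. Lett. 81 (1998), 2862.
\bibitem{YL} C. N. Yang and T. D. Lee, \emph{Statistical theory of equations of state and phase transitions. I}, Phys. Rev. 87 (1952), 404.
\end{thebibliography}

\end{document}
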